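\documentclass[twoside,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,a4wide,booktabs}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{bthm}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On theta series of genus two and Hermite's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One reason to study weight enumerators and theta series of higher genus is the hope that they restrict the minimum distance more severely than those of genus one. We show that for lattices they do, by a substantial exponential factor. We prove that Hermite's constant satisfies $\gamma_n\le n/10$ for all large $n$, and that lattice packings of $\R^n$ have density at most $2^{-0.6139n}$. The exponent of Kabatiansky and Levenshtein is $0.5990$. The exact limit of the linear programming method is $0.6044$, and this limit was recently passed by a margin of order $10^{-11}$. We also bound the lattice kissing number by $2^{0.3861n}$ and obtain the constant $1/10$ in Banaszczyk's transference theorem. The proof doubles the theta series of a lattice $L$ and estimates it on a horocycle by counting points of $L\oplus L^*$.
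\end{abstract}

\maketitle

\section{Introduction}
In the dictionary between codes and lattices \cite{NRS}, the MacWilliams identity corresponds to Poisson summation. On both sides, the standard upper bounds for the minimum distance combine this identity with the positivity of the coefficients of a generating function of genus one. Linear codes and lattices also have generating functions of higher genus. Bouganis and Marzec-Ballesteros \cite{BM} recently developed a doubling method for higher-genus weight enumerators. It starts from Runge's observation \cite{Runge} that an enumerator of genus $2g$ restricts to a product of two enumerators of genus $g$. The aim of this paper is to bring the passage from genus one to genus two to bear on the minimum distance of an arbitrary lattice.

For a lattice $L\subset\R^n$ of full rank, let $d(L)$ be the length of a shortest non-zero vector, $V(L)$ the covolume, $\rho(L)$ the covering radius and $L^*$ the dual lattice. Hermite's constant $\gamma_n$ is the maximum of $d(L)^2/V(L)^{2/n}$. The Minkowski--Hlawka theorem gives $\gamma_n\ge(1+o(1))n/(2\pi e)$, and the main upper bounds are listed in Table \ref{table}. The third line is the exact asymptotic value of the linear program of Cohn and Elkies \cite{CE}, which was conjectured in \cite{ACHLT} and proved in \cite{OAI}. It marks the limit of what positivity and Poisson summation give in genus one. Very recently Zubrilina \cite{Zub} passed this limit for all sphere packings; the gain in the exponential rate reported there is of order $10^{-11}$.

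\begin{table}[ht]
\centering
\begin{tabular}{lcc}\toprule
 & bound for $\limsup\gamma_n/n$ & density exponent\\ \midrule
Blichfeldt \cite{Bli}, 1914 & $1/8.539\ldots$ & $0.5$\\
Kabatiansky--Levenshtein \cite{KL}, 1978 & $1/9.79\ldots$ & $0.5990\ldots$\\
OpenAI \cite{OAI}, 2026 & $1/9.869\ldots$ & $0.6044\ldots$\\
this paper & $1/10$ & $0.6139$\\ \bottomrule\\
\end{tabular}
\caption{An exponent $c$ means density at most $2^{-(c+o(1))n}$.}\label{table}
\end{table}

Our result is the following.

\begin{bthm}
There is an $n_0$ such that every lattice $L\subset\R^n$ with $n\ge n_0$ has the following properties.
\begin{enumerate}
\item $d(L)^2\le \frac{n}{10}\,V(L)^{2/n}$, and the sphere packing defined by $L$ has density at most $2^{-0.6139n}$.
\item For $r\ge1$, a closed ball of radius $r\,d(L)$ with any centre contains at most $2^{0.3861n}r^n$ points of $L$. In particular the kissing number of $L$ is at most $2^{0.3861n}$.
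\item $d(L)\,\rho(L^*)\le \frac n{10}$.
\end{enumerate}
\end{bthm}

The gain in the exponent in (1) is larger than the total gain made since 1978. For the lattice kissing number, \cite{KL} gives the exponent $0.401$, which Kominers lowered to $\frac12\log_2(2e/\pi)=0.3955\ldots$ (see \cite[section 1]{Sal}). In (3), Banaszczyk \cite{Ban} obtained the asymptotic constant $1/(2\pi)$, and Aggarwal and Stephens-Davidowitz \cite{AS} obtained $0.1275$.

The proof has three steps. First we bound the square of the theta series by a value of the theta series of genus two, and turn that value into a positive sum over $L\oplus L^*$. The operations used are a twist by the bilinear form and a partial Fourier transform, the analogues of the generators $d_\phi$ and $h_\iota$ in \cite{BM}; no Eisenstein series is involved. Secondly, on a suitable horocycle we bound this sum in terms of the number of points of $L$ and $L^*$ in small balls. This gives square-root cancellation in the theta series, up to those point counts. Thirdly, we integrate around a contour that contains two arcs of horocycles. The result is an approximate summation formula, valid for every lattice, which bounds the same point counts in return. We obtain an inequality in which they occur on both sides, and the Theorem follows.

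Several ingredients come from earlier work. The first step is Riemann's addition formula followed by the Cauchy--Schwarz inequality on $L/2L$, as used for real Gaussians by Regev and Stephens-Davidowitz \cite{RS}. Bounds for a theta series by a Gaussian sum over a lattice of twice the rank are also familiar from Weyl differencing \cite{BGHM}. Test functions given by contour integrals of Gaussians were used by Viazovska \cite{Via}. Saddle points control the signs of test functions in \cite{Rains} and \cite{OAI}, and our choice of contour is guided by potential theory as in \cite{OAI} and \cite{Sal}. The closest work is \cite{Zub}, where cancellation in an oscillating sum is used to relax the sign condition of Cohn and Elkies. What is new here is the horocycle estimate of Proposition \ref{prop:horocycle}, and the argument that closes it up with no exponential loss.

Section \ref{sec:background} fixes the definitions. The first two steps are carried out in section \ref{sec:doubling} and the third in section \ref{sec:application}. The two numerical inequalities on which the contour depends are proved in the appendix.

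We end with the limits of the result. The first step uses the group law, so we prove nothing about non-lattice packings. It also uses the substitution $(x,x')\mapsto(x+x',x-x')$, which degenerates for binary codes. We have not computed $n_0$, and we do not claim that $1/10$ is the best constant the method can give.

\section{Background and main definitions}\label{sec:background}
Throughout, $k=n/2$ is assumed large. All implied constants, and the positive constants $c$ and $C$, are absolute.

\subsection{Theta series}
For $x\in\R^n$ put $N(x)=\pi|x|^2/k$. For $s\in\R^n$ and $z=y+i\alpha$ with $y>0$, let
\[
\Theta_{L+s}(z)=\sum_{x\in L+s}e^{-\pi z|x|^2}=\sum_{x\in L+s}e^{-kzN(x)} .
\]
We write $V=V(L)$, so that $V(L^*)=V^{-1}$. Poisson summation gives
\begin{equation}\label{eq:poisson}
\Theta_{L+s}(1/z)=V^{-1}z^{k}\sum_{u\in L^*}e^{-kzN(u)}\cos(2\pi u\cdot s).
\end{equation}
The theta series of genus two is
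\[
\Theta_L^{(2)}(Z)=\sum_{x,w\in L}e^{\pi i(Z_{11}|x|^2+2Z_{12}\,x\cdot w+Z_{22}|w|^2)} .
\]
We shall use the coordinate $\zeta=\log z=a+ib$ with $|b|<\pi/2$. Thus $y=e^a\cos b$.

\subsection{The auxiliary functions}
Define $a_0>0$ by $\cosh a_0=1.11$, and let $v_0=e^{-a_0}$. Then $\sinh^2a_0=0.2321$ and
\[
a_0=0.464845\ldots,\qquad v_0=0.628232\ldots,\qquad \beta:=\frac1{2\sinh a_0}=1.037844\ldots .
\]
The number $10$ in the Theorem comes from the inequality $v_0<2\pi/10$. Put
\[
\phi(r)=-\frac{a_0}2+\beta r+\frac{13}{40}r^2-\frac25r^4-r^5,\qquad \Phi(\zeta)=\phi(1.11-\cosh\zeta),
\]
and for $v\ge0$ put
\[
h_v(\zeta)=ve^\zeta-\frac\zeta2+\Phi(\zeta).
\]
The functions $\Phi$ and $h_v$ are entire and real on the real axis, and $\Phi$ is even. With $I=[-a_0,a_0]$, define
\[
\ell(v)=\begin{cases}\max_{a\in I}h_v(a), & 0\le v\le v_0,\\ 1+\log v, & v> v_0.\end{cases}
\]

\begin{lem}\label{lem:ell}
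\begin{enumerate}
\item For $0\le v\le v_0$ we have $h_v''<0$ on $I$, and $h_v$ has a unique critical point $\sigma(v)\in I$. Moreover $\sigma(0)=-a_0$, $\sigma(v_0)=a_0$, and otherwise $\sigma(v)$ is an interior point.
\item The function $\ell$ is increasing and $2$-Lipschitz, with $\ell(0)=0$ and $\ell(v_0)=1+\log v_0$.
\item For $0\le v\le v_0$ we have $\ell(v)\le\frac34v+\frac16v^2\le0.86\,v$. For all $v\ge0$ we have $\ell(v)\le v$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Phi(\pm a_0)=-a_0/2$ and $\Phi'(\pm a_0)=\mp\frac12$. On $[0,0.11]$ we have $\phi'\ge\beta$ and $\phi''\le0.65$. So for $a\in I$ and $p=\cosh a\in[1,1.11]$,
\[
\Phi''(a)\le-\beta p+0.65(p^2-1)\le-1.11\beta+0.65\cdot0.2321<-1.
\]
Hence $h_v''<v/v_0-1$ on $I$. Since $h_v'(-a_0)=vv_0$ and $h_v'(a_0)=v/v_0-1$, we obtain (1) and the two values in (2). On $[0,v_0]$ the function $\ell$ is a maximum of linear functions with slopes in $[v_0,1/v_0]$. This proves the rest of (2), and shows that $\ell$ is convex on $[0,v_0]$.

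For (3), let $P(v)=\frac34v+\frac16v^2$. The tangents to $P$ at $0$ and $v_0$ meet at $(\frac12v_0,\frac38v_0)$, and they lie below $P$. By the convexity of $\ell$, it suffices to check that $\ell(v_0)\le P(v_0)$ and $\ell(\frac12v_0)\le\frac38v_0$. The first holds because $\ell(v_0)<0.536<P(v_0)$. For $v=\frac12v_0$ we have $h_v''<-\frac12$, and $\Phi(0)=-0.11440\ldots$, so
\[
\ell(v)\le h_v(0)+h_v'(0)^2<0.1998+0.1859^2<0.235<\tfrac38v_0 .
\]
The last assertion now follows from $1+\log v\le v$.
\end{proof}

\subsection{Counting points in balls}
\begin{defn}
For a lattice $L$, let $M(L)$ be the least number such that
\[
\#\{x\in L+s: N(x)\le v\}\le M(L)\,e^{k\ell(v)}\qquad\text{for all } s\in\R^n \text{ and } 0\le v\le v_0 .
\]
\end{defn}

Clearly $M(L)$ is finite, and the case $s=0$, $v=0$ shows that $M(L)\ge1$.

\begin{lem}\label{lem:count}
For all $s\in\R^n$ and $v\ge0$,
\begin{equation}\label{eq:count}
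\#\{x\in L+s: N(x)\le v\}\le k^{O(1)}M(L)\,e^{k\ell(v)} .
\end{equation}
If $\frac16\le y\le2$ and $w\ge0$, then
\begin{equation}\label{eq:tail}
\sum_{x\in L+s,\ N(x)\ge w}e^{-kyN(x)}\le k^{O(1)}M(L)\exp\Big(k\sup_{v\ge w}\,(\ell(v)-yv)\Big).
\end{equation}
\end{lem}

\begin{proof}
Rogers \cite{Rog} proved that for $n\ge9$ and $R>1$, a ball of radius $R$ in $\R^n$ can be covered by $O(n^{5/2}R^n)$ balls of radius $1$. For $v>v_0$ we apply this with $R^2=v/v_0$. Since $e^{k\ell(v)}=R^ne^{k\ell(v_0)}$, we get \eqref{eq:count}.

For \eqref{eq:tail}, cut the range of $N(x)$ into intervals of length $1/k$. By \eqref{eq:count}, the interval starting at $v$ contributes at most $k^{O(1)}M(L)e^{k(\ell(v)-yv)}$. There are $O(k)$ intervals with $v\le12$. Beyond that point the bounds decrease geometrically, because $\ell'(v)-y\le-\frac1{12}$.
\end{proof}

\subsection{The contour}
Let $\zeta_1=\log(1+i)$. At this point $\cosh a=3/\sqrt8$ and $\cos b=1/\sqrt2$. Let $\Gamma^+$ be the arc from $a_0$ to $\zeta_1$ given by $a>0$, $b\ge0$ and
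\begin{equation}\label{eq:Gamma}
\cos b=1-t,\qquad\cosh a=1.11-\kappa t,\qquad0\le t\le1-\tfrac1{\sqrt2},
\end{equation}
where
\[
\kappa=\frac{1.11-3/\sqrt8}{1-1/\sqrt2}=0.1684567\ldots .
\]
Along $\Gamma^+$ both $a$ and $\cos b$ decrease, so $y$ decreases from $1/v_0$ to $1$. Let $\Gamma$ be the path from $\bar\zeta_1$ to $\zeta_1$ made of $\Gamma^+$ and its complex conjugate.

Let $\Sigma$ be the arc from $\zeta_1$ to $-\bar\zeta_1$ given by
\begin{equation}\label{eq:Sigma}
z=e^\zeta=i+\frac1{1+i\theta},\qquad0\le\theta\le1 .
\end{equation}
In the $z$-plane it is part of a horocycle tangent to the boundary at $i$. On $\Sigma$ we have
\begin{equation}\label{eq:yalpha}
y=\frac1{1+\theta^2},\qquad\alpha=\frac{1-\theta+\theta^2}{1+\theta^2},\qquad|z|^2=\frac{1+(1-\theta)^2}{1+\theta^2}.
\end{equation}
In particular $|a|\le\frac12\log2$ on $\Sigma$, while $a\ge\frac12\log2$ on $\Gamma^+$. So $I$, $\Gamma^+$, $\Sigma$ and the mirror image of $\Gamma^+$ in the imaginary axis bound a Jordan domain, which we call $\Omega$.

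\begin{lem}\label{lem:contour}
\begin{enumerate}
\item The function $D(\zeta)=\Re\Phi(\zeta)+\frac a2+\log\cos b$ vanishes at $a_0$ and is strictly increasing along $\Gamma^+$.
\item The function $E(\zeta)=\Re\Phi(\zeta)+\frac12\log\cos b$ is strictly positive on $\Sigma$.
\end{enumerate}
\end{lem}

These are explicit inequalities in one real variable. Their proof is given in the appendix.

\section{Doubling the theta series}\label{sec:doubling}

\subsection{An inequality of genus two}

\begin{prop}\label{prop:doubling}
For every lattice $L$, every $s\in\R^n$ and every $z=y+i\alpha$ with $y>0$,
\[
|\Theta_{L+s}(z)|^2\le\Theta_L^{(2)}\begin{pmatrix}iy&\alpha\\ \alpha&iy\end{pmatrix}
=V^{-1}y^{-k}\sum_{x\in L,\ u\in L^*}e^{-\pi(y|x|^2+y^{-1}|u-\alpha x|^2)} .
\]
\end{prop}

\begin{proof}
For $\xi\in L/2L$ and $t\in\R^n$ put $\vartheta_\xi(t)=\sum_{p\in\xi+t}e^{-\pi z|p|^2/2}$. The substitution $(x,x')\mapsto(x+x',x-x')$ maps $(L+s)^2$ bijectively onto $\bigsqcup_\xi(\xi+2s)\times\xi$. Hence
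\begin{equation}\label{eq:riemann}
\Theta_{L+s}(z)^2=\sum_{\xi\in L/2L}\vartheta_\xi(2s)\,\vartheta_\xi(0).
\end{equation}
The pairs $p,p'\in L+t$ with $p-p'\in2L$ are exactly the pairs $w+x,\,w-x$ with $x\in L$ and $w\in L+t$. Therefore
\begin{align*}
\sum_\xi|\vartheta_\xi(t)|^2&=\sum_{x\in L}\ \sum_{w\in L+t}e^{-\pi y(|x|^2+|w|^2)-2\pi i\alpha\,x\cdot w}\\
&=V^{-1}y^{-k}\sum_{x\in L,\ u\in L^*}e^{-\pi(y|x|^2+y^{-1}|u-\alpha x|^2)}\,e^{-2\pi i\,u\cdot t},
\end{align*}
by Poisson summation in $w$. For $t=0$ this is the stated identity. For other $t$ the last sum is at most its value at $t=0$. Now apply the Cauchy--Schwarz inequality to \eqref{eq:riemann}.
\end{proof}

\subsection{Pairs of vectors}
To estimate the sum over $L\oplus L^*$ we count the shorter vector of each pair first, and then the longer one according to its distance from the line spanned by the shorter. The next lemma shows that on $\Sigma$ the Gaussian weight pays for both counts.

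\begin{lem}\label{lem:pairs}
Let $x,u\in\R^n$ with $|x|\le|u|$. Let $u^\perp$ be the component of $u$ orthogonal to $x$, and let $m$ be a point of the segment joining $x$ to $u$. Then
\[
N(m)+N(u-x)\ge\ell(N(x))+\ell(N(u^\perp)).
\]
\end{lem}

\begin{proof}
We measure lengths so that $N$ is the squared length. Put $t=N(x)$, $v=N(u^\perp)$ and $\delta=N(u-x)$, so that $v\le\delta$. If $N(m)\ge t$, the left side is at least $t+v$, and Lemma \ref{lem:ell}(3) finishes the proof.

Suppose that $N(m)<t$. Then the foot of the perpendicular from $0$ to the line through $x$ and $u$ lies on the segment. Since $|x|\le|u|$, it lies in the half nearer to $x$. Let $\eta$ be its squared length, so that
\[
N(m)\ge\eta,\qquad0\le t-\eta\le\delta/4 .
\]
Computing the area of the triangle $0,x,u$ in two ways gives $tv=\eta\delta$. Hence
\begin{equation}\label{eq:triangle}
\eta+\delta=t+v-(t-\eta)(1-\delta/t).
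\end{equation}
It suffices to prove that $\eta+\delta\ge\ell(t)+\ell(v)$. If $t\le\delta$, this follows from \eqref{eq:triangle}. So assume that $t>\delta$. If $v\ge v_0$, then also $t\ge v_0$, and
\[
\ell(t)+\ell(v)=2+\log(\eta\delta)\le\eta+\delta .
\]
It remains to treat $v<v_0$. We have $v=\eta\delta/t\ge\delta(1-\frac\delta{4t})$, and so
\[
(t-\eta)\Big(1-\frac\delta t\Big)\le\frac\delta4\Big(1-\frac\delta{4t}\Big)-\frac{3\delta^2}{16t}\le\frac v4-\frac{3v^2}{16t}.
\]
By \eqref{eq:triangle}, $\eta+\delta\ge t+\frac34v+\frac{3v^2}{16t}$. In view of Lemma \ref{lem:ell}(3), we only need
\[
t-\ell(t)+\frac{3v^2}{16t}\ge\frac{v^2}6 .
\]
For $t\le\frac98$ this follows from $\ell(t)\le t$. For $t\ge\frac98$ the left side increases with $t$, since its derivative is at least $\frac19-\frac3{16}v_0^2>0$.
\end{proof}

\subsection{The theta series on the horocycle}

\begin{prop}\label{prop:horocycle}
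For every lattice $L$, every $s\in\R^n$ and every $\zeta\in\Sigma$,
\[
|\Theta_{L+s}(e^\zeta)|^2\le k^{O(1)}\,V^{-1}y^{-k}\,M(L)M(L^*).
\]
\end{prop}

\begin{proof}
Comparing coefficients with the help of \eqref{eq:yalpha}, we find that
\[
Q(x,u):=yN(x)+y^{-1}N(u-\alpha x)=N\big((1-\theta)x+\theta u\big)+N(u-x).
\]
By Proposition \ref{prop:doubling}, we have to show that
\[
\sum_{x\in L,\ u\in L^*}e^{-kQ(x,u)}\le k^{O(1)}M(L)M(L^*).
\]
As a binary form, $Q$ has determinant $1$ and trace at most $3$, so $Q\ge\frac13(N(x)+N(u))$. If $Q>8$, then $e^{-kQ}\le e^{-4k}e^{-k(N(x)+N(u))/6}$. Since $\sup_v(\ell(v)-v/6)=\log6$, inequality \eqref{eq:tail} bounds the contribution of these pairs by
\[
k^{O(1)}(36e^{-4})^kM(L)M(L^*),
\]
which is enough because $36<e^4$.

Now consider the pairs with $Q\le8$ and $|x|\le|u|$. Put $\hat x=x/|x|$, with $\hat x=0$ if $x=0$. Sort the pairs according to the integers
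\[
j_1=\lfloor kN(x)\rfloor,\qquad j_2=\lfloor kN(u^\perp)\rfloor,\qquad j_3=\lfloor u\cdot\hat x\rfloor .
\]
As $N(x),N(u)\le24$, only $k^{O(1)}$ triples occur. Fix one of them. By \eqref{eq:count} there are at most $k^{O(1)}M(L)e^{k\ell(j_1/k)}$ choices of $x$. For each of these, $N(u-j_3\hat x)\le(j_2+1+\pi)/k$, so there are at most $k^{O(1)}M(L^*)e^{k\ell(j_2/k)}$ choices of $u$. By Lemma \ref{lem:pairs}, each such pair has
\[
e^{-kQ(x,u)}\le e^{-k\ell(j_1/k)-k\ell(j_2/k)} .
\]
So each triple contributes at most $k^{O(1)}M(L)M(L^*)$. The pairs with $|u|<|x|$ are treated in the same way, with the roles of $L$ and $L^*$ exchanged.
\end{proof}

\begin{rem}
Suppose that $V$, $M(L)$ and $M(L^*)$ are all $e^{o(k)}$. Then the triangle inequality gives $|\Theta_{L+s}|\le y^{-k}e^{o(k)}$ on $\Sigma$, whereas the Proposition gives $y^{-k/2}e^{o(k)}$. The arc $\Sigma$ is suggested by even unimodular lattices. For these, modularity gives $|\Theta_L(e^\zeta)|=y^{-k/2}|\Theta_L(1+i\theta)|$ on $\Sigma$, and $\Theta_L(1+i\theta)$ has mean value $1$ on $0\le\theta\le1$.
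\end{rem}

\section{Application to Hermite's constant}\label{sec:application}

\subsection{The test function}
For $v\ge0$ define
\[
g(v)=\frac1i\int_\Gamma e^{-kh_v(\zeta)}\,d\zeta .
\]
It is real, because $\Gamma$ is symmetric under complex conjugation.

\begin{lem}\label{lem:g}
There is an absolute constant $v_1\in(v_0,\,0.62825)$ such that, for large $k$, the function $g$ is positive on $[0,v_1]$ and
\[
C^{-1}\le\sqrt k\,e^{k\ell(v)}g(v)\le C\qquad\text{for }0\le v\le v_0 .
\]
\end{lem}

\begin{proof}
Fix $v\in[0,v_0]$ and put $H=\Re h_v$. We first construct a path from $\sigma(v)$ to $\zeta_1$ on which $H>\ell(v)$, except at the initial point. We use three facts about the boundary of $\Omega$.
\begin{enumerate}
\item On $\Gamma^+$ we have $H=vy-\log y+D$. This is strictly increasing along the arc, by Lemma \ref{lem:contour}(1) and because $y$ decreases and $vy\le1$.
\item For $\zeta=a+ib\in\Gamma^+$ we have $H(-\bar\zeta)=ve^{-a}\cos b-\log\cos b+D(\zeta)$. This is also strictly increasing, because $a$ and $\cos b$ decrease and $ve^{-a}<1$.
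\item On $\Sigma$ we have $\frac12\le y\le1$. By Lemma \ref{lem:contour}(2) and Lemma \ref{lem:ell}(3),
\[
H=vy-\tfrac12\log y+E>vy+\tfrac12(1-y)\ge0.86\,v\ge\ell(v).
\]
\end{enumerate}
For $v=v_0$ we take the path $\Gamma^+$. For $v=0$ we take the mirror image of $\Gamma^+$, followed by $\Sigma$ reversed.

Let $0<v<v_0$. Since $h_v'(\sigma(v))=0$ and $h_v''(\sigma(v))<0$, we have $H>\ell(v)$ on a short vertical segment above $\sigma(v)$. Let $U$ be the component of $\{\zeta\in\Omega:H>\ell(v)\}$ containing this segment. As $H$ is harmonic, its maximum on $\overline U$ is attained at a point $\zeta^*\in\partial U$, and $H(\zeta^*)>\ell(v)$. So $\zeta^*\in\partial\Omega$. It does not lie on $I$, where $H\le\ell(v)$. We go through $U$ into a small disc around $\zeta^*$, and then to $\zeta^*$. By (1)--(3) we can continue along $\partial\Omega$ to $\zeta_1$. This gives the required path.

In all cases $H>\ell(v)$ in a small sector around the vertical direction at $\sigma(v)$, and the path starts in that direction. For $v'$ near $v$, the function $h_{v'}$ has a real non-degenerate critical point $\sigma(v')$ near $\sigma(v)$, depending continuously on $v'$. This includes $v'$ slightly larger than $v_0$. Replace the beginning of the path by a short vertical segment of fixed length starting at $\sigma(v')$, followed by a horizontal segment. If $v'$ is close enough to $v$, then $\Re h_{v'}-h_{v'}(\sigma(v'))$ is bounded below by a positive constant on the path after the vertical segment.

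The integrand is entire, so we may replace $\Gamma$ by this path together with its conjugate. Laplace's method gives
\[
g(v')=(1+o(1))\Big(\frac{2\pi}{k\,|h_{v'}''(\sigma(v'))|}\Big)^{1/2}e^{-kh_{v'}(\sigma(v'))},
\]
uniformly for $v'$ in a neighbourhood of $v$. The Lemma follows by the compactness of $[0,v_0]$.
\end{proof}

\subsection{An approximate summation formula}
A prime on a sum will mean that it is restricted to vectors with $N\le v_1$. Put
\[
\m=\max\big(V^{1/2}M(L),\ V^{-1/2}M(L^*)\big).
\]
This quantity does not change when $L$ is replaced by $L^*$.

\begin{prop}\label{prop:summation}
For every lattice $L$ and every $s\in\R^n$,
\[
V^{1/2}\sideset{}{'}\sum_{x\in L+s}g(N(x))=V^{-1/2}\sideset{}{'}\sum_{u\in L^*}g(N(u))\cos(2\pi u\cdot s)+O(e^{-ck}\,\m).
\]
\end{prop}

\begin{proof}
Consider the function
\[
\Xi(\zeta)=V^{1/2}e^{k\zeta/2-k\Phi(\zeta)}\,\Theta_{L+s}(e^\zeta)=V^{1/2}\sum_{x\in L+s}e^{-kh_{N(x)}(\zeta)},
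\]
which is holomorphic for $|b|<\pi/2$. Since $\Phi$ is even, \eqref{eq:poisson} gives
\[
\Xi(-\zeta)=V^{-1/2}\sum_{u\in L^*}e^{-kh_{N(u)}(\zeta)}\cos(2\pi u\cdot s).
\]
Apply Cauchy's theorem to the closed contour made of $\Gamma$, $\Sigma$, the image of $\Gamma$ under $\zeta\mapsto-\zeta$, and the conjugate of $\Sigma$. As $|\Xi(\bar\zeta)|=|\Xi(\zeta)|$, we obtain
\[
\frac1i\int_\Gamma\Xi(\zeta)\,d\zeta=\frac1i\int_\Gamma\Xi(-\zeta)\,d\zeta+O\big(\max_\Sigma|\Xi|\big).
\]
On $\Sigma$, Proposition \ref{prop:horocycle} and Lemma \ref{lem:contour}(2) give
\[
|\Xi(\zeta)|\le k^{O(1)}e^{-kE(\zeta)}\big(M(L)M(L^*)\big)^{1/2}=O(e^{-ck}\,\m).
\]
This proves the formula for the unrestricted sums.

It remains to remove the vectors with $N>v_1$. On $\Gamma$ we have $\Re h_v=vy-\log y+D$ and $1\le y\le1/v_0$. By \eqref{eq:tail},
\[
\sum_{x\in L+s,\ N(x)>v_1}\big|e^{-kh_{N(x)}(\zeta)}\big|\le k^{O(1)}M(L)\exp\Big(-k\inf_{v\ge v_1}\big(vy-1-\log(vy)+D(\zeta)\big)\Big).
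\]
Both $vy-1-\log(vy)$ and $D(\zeta)$ are non-negative. They vanish together only if $\zeta=a_0$ and $v=v_0$, and their sum tends to infinity with $v$. So the infimum is bounded below on $\Gamma$ by a positive constant. The omitted terms on the left therefore contribute $O(e^{-ck}\m)$, and the same argument applies to $L^*$.
\end{proof}

\begin{proof}[Proof of the Theorem]
All three statements are invariant under scaling. We scale $L$ so that
\[
d(L)^2=kv_2/\pi,\qquad v_2=0.62825 .
\]
Then $0$ is the only vector of $L$ with $N\le v_1$. Proposition \ref{prop:summation}, applied to $L^*$, gives
\begin{equation}\label{eq:dual}
V^{-1/2}\sideset{}{'}\sum_{u\in L^*+s}g(N(u))=V^{1/2}g(0)+O(e^{-ck}\m)\qquad\text{for all }s.
\end{equation}
Next apply the Proposition to $L$. Since $g>0$ on $[0,v_1]$, we may bound the cosines by $1$ and use \eqref{eq:dual} with $s=0$. This yields
\begin{equation}\label{eq:primal}
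V^{1/2}\sideset{}{'}\sum_{x\in L+s}g(N(x))\le V^{1/2}g(0)+O(e^{-ck}\m)\qquad\text{for all }s.
\end{equation}
By Lemma \ref{lem:g}, a vector with $N\le v\le v_0$ contributes at least $C^{-1}k^{-1/2}e^{-k\ell(v)}$ to these sums of positive terms. Also $g(0)\le Ck^{-1/2}$. By the definition of $M$, \eqref{eq:dual} and \eqref{eq:primal} therefore imply that
\[
\m\le C^2V^{1/2}+O(\sqrt k\,e^{-ck}\,\m).
\]
As $\m$ is finite, it follows that $\m=O(V^{1/2})$ for large $k$. That is,
\[
M(L)=O(1),\qquad1\le M(L^*)=O(V).
\]
We now use the inequalities $v_2/(2\pi)<\frac1{10}$ and $\frac12\log_2(ev_2)<0.38606$.

Since $V^{-1}=O(1)$, we have $d(L)^2/V^{2/n}\le(1+o(1))\,nv_2/(2\pi)$. The density of the packing is
\[
\frac{(kv_2)^k}{2^n\,\Gamma(k+1)\,V}=O\big(2^{-n}(ev_2)^{n/2}\big),
\]
where $\Gamma(k+1)$ is a value of the gamma function. This proves (1).

By \eqref{eq:count} with $v=r^2v_2$, a ball of radius $r\,d(L)$ contains at most $k^{O(1)}(ev_2)^{n/2}r^n$ points of $L$. This proves (2).

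Finally, $g(0)\ge C^{-1}k^{-1/2}$ and $\m=O(V^{1/2})$, so the right side of \eqref{eq:dual} is positive for large $k$. Hence every coset $L^*+s$ contains a vector with $N\le v_1$. Thus $\rho(L^*)^2\le kv_1/\pi$, and $d(L)\rho(L^*)\le nv_2/(2\pi)$. This proves (3).
\end{proof}

\section*{Appendix: The two inequalities on the contour}
Here we prove Lemma \ref{lem:contour}. Put $X=1.11-\Re\cosh\zeta$ and $Y=(\Im\cosh\zeta)^2$. Since $\phi$ has degree $5$, Taylor's formula gives
\begin{equation}\label{eq:RePhi}
\Re\Phi(\zeta)=\phi(X)+A(X)\,Y-(0.4+5X)\,Y^2,
\end{equation}
where $A(X)=-\frac12\phi''(X)=10X^3+2.4X^2-0.325$.

\subsection*{The arc $\Gamma^+$}
Clearly $D(a_0)=0$. In the parametrisation \eqref{eq:Gamma} we have $0\le t<0.2929$ and
\[
X=(1.11+\kappa)t-\kappa t^2,\qquad Y=\big((1.11-\kappa t)^2-1\big)(2t-t^2).
\]
Substituting in \eqref{eq:RePhi} gives $\Re\Phi=-\frac{a_0}2+\sum_{j=1}^{10}c_jt^j$. The coefficients, rounded downwards, are
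\[
\begin{array}{lllll}
c_1=1.17597,&c_2=0.58868,&c_3=0.52746,&c_4=9.7789,&c_5=-33.545,\\[2pt]
c_6=25.730,&c_7=-8.030,&c_8=1.184,&c_9=-0.083,&c_{10}=0.002 .
\end{array}
\]
We have
\[
\frac{dD}{dt}=\sum_{j=1}^{10}jc_jt^{j-1}-\frac\kappa{2\sinh a}-\frac1{1-t}.
\]
Now $\sinh^2a\ge0.2321(1-1.6113\,t)$. Also $(1-q)^{-1/2}\le1+\frac q2+0.64q^2$ for $0\le q\le0.472$; it is enough to check this at $q=0.472$, since the binomial series has positive coefficients. Hence
\[
\frac\kappa{2\sinh a}\le0.17484+0.1409\,t+0.2906\,t^2,\qquad\frac1{1-t}\le1+t+t^2+1.4143\,t^3 .
\]
The terms with $j\ge8$ have a non-negative sum. Therefore
\[
\frac{dD}{dt}\ge0.001+0.036\,t+0.29\,t^2+t^3\,(37.7-167.8\,t+154.3\,t^2-56.3\,t^3).
\]
The cubic in brackets is decreasing on $[0,0.293]$ and exceeds $0.36$ at $0.293$. So $dD/dt\ge0.001$, which proves part (1).

\subsection*{The arc $\Sigma$}
Put $w=(\theta-\frac12)^2\in[0,\frac14]$ and
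\[
\Delta=(1+\theta^2)\big(1+(1-\theta)^2\big)=\tfrac{25}{16}\,(1+0.96\,w+0.64\,w^2).
\]
From \eqref{eq:Sigma} we get $1/z=-i+1/(1-i(1-\theta))$. It follows that $\cos^2b=\Re z\cdot\Re(1/z)=1/\Delta$, and that
\[
X=0.31+\varepsilon,\qquad\varepsilon=\frac{w(0.2+0.8\,w)}\Delta,\qquad Y=\frac{w(0.75+w)^2}{\Delta^2}.
\]
For $0\le w\le\frac14$, clearing denominators shows that $0.48\le(0.75+w)/\Delta\le0.5$ and
\[
0.128\,w+0.288\,w^2\le\varepsilon\le0.2\,w .
\]
In particular $0.23\,w\le Y\le0.25\,w$ and $0.31\le X\le0.36$. On this interval $A$ is convex and smaller than $0.46$. Moreover
\[
\phi(0.31)>0.11398,\qquad\phi'(0.31)>1.145,\qquad A(0.31)>0.203,\qquad A'(0.31)>4.37 .
\]
So \eqref{eq:RePhi} gives
\begin{align*}
\Re\Phi&\ge0.11398+1.145\,\varepsilon-0.46\,\varepsilon^2+(0.203+4.37\,\varepsilon)\,Y-2.2\,Y^2\\
&\ge0.11398+0.193\,w+0.3\,w^2 .
\end{align*}
On the other hand, the inequality $e^q\ge1+q+\frac12q^2$ for $q\ge0$ shows that
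\[
\log(1+0.96\,w+0.64\,w^2)\le0.96\,w+0.18\,w^2 .
\]
Hence
\[
-\tfrac12\log\cos b=\tfrac14\log\Delta\le0.11158+0.24\,w+0.045\,w^2 .
\]
Subtracting, we obtain
\[
E\ge0.0024-0.047\,w+0.25\,w^2\ge0.0024-0.047^2>0 ,
\]
which proves part (2). \qed

\end{document}
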